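\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\Ka}{\mathcal{K}}
\def\G{\Gamma}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Sharp asymmetric sum-product estimates over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be any field, and let $C\subseteq F^*$ be a finite set with $|CC|\le|C|^{1+\delta}$ which is not concentrated in a dilate of a small finite subfield. We prove that for \emph{arbitrary} sets $A,B\subseteq F$ of size polynomial in $|C|$,
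$$|A+cB|\ge |A||B|\,|C|^{-\eps}$$
for almost all $c\in C$. We also prove that if $|AB|\le|A||B|^{\delta}$ for a set $B$ with $|B|\ge|A|^{\eps}$, subject to the same subfield condition, then $|kA|\ge|A|^k|B|^{-\eps}$. Both bounds are best possible up to $\eps$. The case $B=A$ gives the qualitative form of the weak Erd\H os--Szemer\'edi conjecture in every characteristic, with finite subfields as the only obstruction.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field of any characteristic and $F^*=F\setminus\{0\}$. This paper concerns the additive effect of dilating by elements of an approximate multiplicative group. Roche-Newton, Rudnev and Shkredov, \cite{RRS}, pointed out that this is the worst case for incidence geometry. Their inequality $|A\pm A|^2|AA|^3\gg|A|^6$ gives the exponent $\frac32$ for the sumset of a set with few products, whereas the \emph{weak Erd\H os--Szemer\'edi conjecture} predicts $2$.

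We obtain the exponent $2$ in a much wider setting. The field is arbitrary, the sets being added need no multiplicative structure of their own, and the approximate group may be far smaller than they are. For instance, let $\G$ be a multiplicative subgroup of $\F_q$ which lies in no proper subfield, with $1/\delta\le|\G|<q^\delta$. Then every set $A\subseteq\F_q$ with $|A|\le|\G|^{1/\eps}$ satisfies
$$|A+\gamma A|\ge|A|^2|\G|^{-\eps}$$
for most $\gamma\in\G$. Here $\delta>0$ depends on $\eps$ alone.

We write $kA$ for the $k$-fold sumset and $A^{(k)}$ for the $k$-fold product set. Sets called $A,B,C,D$ are finite and non-empty. Random variables take finitely many values, and $H$ and $I$ denote Shannon entropy and mutual information, with natural logarithms. The symbols $\ll$, $\gg$, $O$, $o$ have their usual meaning.

All our estimates come from the following theorem.

\begin{theorem}\label{t:main}
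For every integer $k\ge2$ and every $0<\eps\le\frac12$ there is $\delta>0$ with the following property. Let $F$ be a field, $C,D\subseteq F^*$, $B\subseteq F$ and $N=|C|\ge1/\delta$. Suppose that
$$|CC|\le N^{\delta}|C|,\qquad |DC|\le N^\delta|D|,\qquad |B|,|D|\le N^{1/\eps}.$$
Let $x_1,\dots,x_k\in D$ and $b_1,\dots,b_k\in B$ be uniform and independent. Suppose that at least one of the inequalities
\begin{align}
H(x_1+\dots+x_k)&\le k\log|D|-\eps\log N,\label{f:def1}\\
H(x_1b_1+\dots+x_kb_k\mid x_1,\dots,x_k)&\le k\log|B|-\eps\log N\label{f:def2}
\end{align}
holds. Then there is a finite subfield $G$, with $|G|\le N^{1/\delta}$, some dilate of which contains more than $N^{1-\eps}$ elements of $C$. If $C$ is a group and $DC=D$, then one can ensure that $C\subseteq G$.
\end{theorem}

\begin{remark}
The proof uses no incidence theorem, no Freiman-type theorem and no subspace theorem. We take many copies of a random variable and condition one linear form in them on several others. Among the resulting objects we pass to extremal ones. For these, the entropy of $a_1Y_1+\dots+a_nY_n$ behaves like a Weil height of the point $(a_1:\dots:a_n)$, although the field may be finite. A short linear relation between elements of height zero forces the archimedean part of this height to vanish, and this lets us make the doubling as small as we wish. The relation is found by a separate argument with long sums. In the end the elements of small height fill a finite subfield.

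Several ideas are borrowed. The fibring inequality, its use at a near-extremiser, and the subsequent use of the entropic Balog--Szemer\'edi--Gowers lemma come from Gowers, Green, Manners and Tao, \cite{GGMT}. Raghavan, \cite{Ra}, adapted that method to the growth of long sums without a torsion assumption. Cohen and Zakharov, \cite{CZ}, treated sets with $|A+A|\le|A|^{2-\eps}$ in $\F_2^n$, and Proposition \ref{p:moderate} below is a soft analogue of their theorem. The splitting into pieces resembles Ar\i kan's polarisation, \cite{Ar}. The properties of our height are modelled on globally valued fields, \cite{BDHS}, and the congruence in Lemma \ref{l:frob} is that of Dobrowolski, \cite{Do}. The last step is the quotient set argument going back to \cite{BKT}.
\end{remark}

\section{Sum-product type estimates}

Here we deduce the main estimates from Theorem \ref{t:main} and then compare them with earlier work. Call a set $C\subseteq F^*$ \emph{$(\eps,\delta)$-spread} if $|C|\ge1/\delta$ and
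$$|C\cap xG|\le|C|^{1-\eps}$$
for every $x\in F^*$ and every finite subfield $G$ with $|G|\le|C|^{1/\delta}$. The displayed condition is vacuous in characteristic zero, and in characteristic $p$ when $|C|<p^\delta$.

\begin{theorem}\label{t:ABC}
For every $0<\eps\le\frac12$ there is $\delta>0$ such that the following holds in every field. Let $C$ be $(\eps,\delta)$-spread, with $|CC|\le|C|^{1+\delta}$. Then for any $A,B\subseteq F$ with $|A|,|B|\le|C|^{1/\eps}$ one has
\begin{equation}\label{f:ABC}
|A+cB|\ge|A||B|\,|C|^{-\eps}
\end{equation}
for all but at most $|C|^{1-\delta}$ elements $c\in C$.
\end{theorem}

\begin{proof}
Let $C_0$ be the set of $c$ violating \eqref{f:ABC}, and suppose that $|C_0|>|C|^{1-\delta}$. Put $k=\lceil2/\eps^2\rceil$, and take independent uniform $a\in A$, $x_i\in C_0$, $b_i\in B$. Then
$$H(a+x_ib_i\mid x_i)-H(a)\le\log|B|-\eps\log|C|.$$
By the submodularity inequality \eqref{f:KV} below,
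\begin{align*}
H(x_1b_1+\dots+x_kb_k\mid x_1,\dots,x_k)&\le\log|A|+k(\log|B|-\eps\log|C|)\\
&\le k\log|B|-\log|C|.
\end{align*}
For small $\delta$, Theorem \ref{t:main} applies with $\eps/2$ in place of $\eps$ and with $C_0$ in place of both $C$ and $D$. It gives a subfield $G$ with $|G|\le|C|^{1/\delta}$ and $|C_0\cap xG|>|C_0|^{1-\eps/2}\ge|C|^{1-\eps}$ for some $x$. This is a contradiction.
\end{proof}

\begin{theorem}\label{t:asym}
For every $k\ge2$ and $0<\eps\le\frac12$ there is $\delta>0$ such that the following holds in every field. Let $A,B\subseteq F^*$, where $B$ is $(\eps,\delta)$-spread and $|B|\ge|A|^\eps$. Then
$$|AB|>|A||B|^\delta\qquad\text{or}\qquad|kA|\ge|A|^k|B|^{-\eps}.$$
\end{theorem}

\begin{proof}
Suppose that both inequalities fail. Let $\eps_1=\eps^2/8$, let $\delta_1\le\eps_1$ be given by Theorem \ref{t:main} for $k,\eps_1$, and put $s=\lceil2/(\eps\delta_1)\rceil$. We use the Pl\"unnecke inequality, \cite[Chapter 6]{TV}: if $|AB|\le K|A|$, then for each $j$ some non-empty $A'\subseteq A$ has $|A'B^{(j)}|\le K^j|A'|$.

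For small $\delta$ it gives $|B^{(2^s)}|\le|B|^{2/\eps}$. Hence there is a power of two $j<2^s$ such that $C=B^{(j)}$ satisfies $|CC|\le|B|^{\delta_1}|C|$. Its size $N$ lies between $|B|$ and $|B|^{2/\eps}$. Next, remove subsets $A'$ from $A$ one after another, for as long as half of $A$ remains. Their union $D$ satisfies
$$|D|\ge|A|/2,\qquad|DC|\le(2|B|^\delta)^j|D|\le N^{\delta_1}|D|.$$
Since $|kD|\le2^k|D|^kN^{-\eps^2/2}$, inequality \eqref{f:def1} holds with $\eps_1$.

We obtain a subfield $G$ with $|G|\le N^{1/\delta_1}\le|B|^{1/\delta}$ and a set $T=C\cap xG$ with $|T|>N^{1-\eps_1}$. Elements of $B$ from different cosets of $G^*$ give disjoint dilates of $T$ inside $BC$. So $B$ meets at most $|CC|/|T|<N^{2\eps_1}\le|B|^{\eps/2}$ cosets, and $B$ is not spread.
\end{proof}

\begin{corollary}\label{c:wes}
With $k,\eps,\delta$ as in Theorem \ref{t:asym}, every $(\eps,\delta)$-spread set $A$ with $|AA|\le|A|^{1+\delta}$ satisfies $|kA|\ge|A|^{k-\eps}$.
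\end{corollary}

\begin{remark}
The Szemer\'edi--Trotter theorem is now known for sets which are small in terms of the characteristic, by the work of Lewko, \cite{Le}, and Miao and Xie, \cite{MX}. For such sets it gives
$$\max_{c\in C}|A+cB|\gg\min\big(|A||B|,\sqrt{|A||B||C|}\big).$$
This is sharp when $A=B$ is an interval and $C$ consists of fractions of small height. Thus if $|A|=|B|=|C|^{100}$, incidence geometry gives $|C|^{100.5}$. For $C$ with few products, Theorem \ref{t:ABC} gives $|C|^{200-\eps}$.
\end{remark}

\begin{remark}
In characteristic zero Corollary \ref{c:wes} is known. It is due to Bourgain and Chang, \cite{BC}, over $\mathbb Q$. Over $\mathbb C$ it follows from the work of Chang and of Mudgal, which combines the subspace theorem with \cite{GGMT}; see \cite{HMS} for an account. We are not aware of Theorems \ref{t:ABC} and \ref{t:asym} having been known even over $\mathbb R$.

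For general finite fields, the sum-product theorem of Li and Roche-Newton, \cite{LR}, gives the exponent $\frac{12}{11}$ under a subfield condition. Results for subgroups are discussed in Section \ref{s:subgroups}. Note that the full Erd\H os--Szemer\'edi conjecture is false over $\mathbb R$, over finite fields and over function fields, \cite{BSSZ}.
\end{remark}

\begin{remark}
Our $\delta$ comes from a compactness argument and is not explicit. In particular, we do not obtain the algebraic relation between $\delta$ and $\eps$ which is part of the formulation in \cite{RRS}. Nor do we get an upper bound for additive energy, or a better exponent for $\max(|A+A|,|AA|)$ when $A$ is a general set.
\end{remark}

\section{Entropy of linear forms}

A \emph{source} is a pair $Y=(Y\mid U)$, where $Y$ is a random element of $F$ and $U$ is another random variable, called the \emph{label}. We put $H(Y)=H(Y\mid U)$. More generally, \emph{every entropy and mutual information is conditional on the labels of all the sources involved}. When sources are added, one takes independent copies and keeps all the labels. Thus $Y+Y$ is a sum of two independent copies.

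For a non-zero vector $a\in F^n$ we write $a\cdot Y=a_1Y+\dots+a_nY$. Let $\one_n=(1,\dots,1)\in F^n$ and $H_Y(n)=H(\one_n\cdot Y)$.

We do not distinguish between sources which differ by a translation depending on the label, or by an independent addition to the label. A \emph{refinement} of $Y$ is obtained by adding information to the label. If $Y'$ refines $Y$, then $H(Y'+Z)\le H(Y+Z)$ for every source $Z$.

Recall that $\max(H(X),H(Y))\le H(X+Y)\le H(X)+H(Y)$, and that
\begin{equation}\label{f:KV}
H(X+Y+Z)+H(Z)\le H(X+Z)+H(Y+Z),
\end{equation}
see \cite[Appendix A]{GGMT}. In particular $H_Y(n)$ is concave in $n\ge0$, with $H_Y(0)=0$.

We also need a form of the Ruzsa triangle inequality. Let $X_0,\dots,X_r$ have any joint distribution, and let $W_1,\dots,W_r$ be independent of them and of each other. Then
\begin{equation}\label{f:ruzsa}
H\Big(\sum_{i=0}^rX_i\Big)+\sum_{i=1}^rH(W_i)\le H\Big(X_0-\sum_{i=1}^rW_i\Big)+\sum_{i=1}^rH(X_i+W_i).
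\end{equation}
Indeed, the $r+1$ variables on the right determine $\sum X_i$, and their joint entropy given all the $X_i$ equals $\sum H(W_i)$.

For a source $Y$ and $\lambda\in F^*$ put
$$\kappa(Y)=H(Y+Y)-H(Y),\qquad d_Y(\lambda)=H(Y-\lambda Y)-H(Y).$$
Both are non-negative. Also $d_Y(-1)=\kappa(Y)$ and $d_Y(1/\lambda)=d_Y(\lambda)$.

\begin{lemma}\label{l:dist}
Whenever the arguments are non-zero,
$$d_Y(\lambda\mu)\le d_Y(\lambda)+d_Y(\mu),\qquad d_Y(\lambda+\mu)\le d_Y(\lambda)+d_Y(\mu)+2\kappa(Y).$$
Moreover, for any source $Y'$,
\begin{equation}\label{f:common}
d_Y(\lambda)\le H(Y+\lambda Y')+H(Y+Y')-H(Y)-H(Y').
\end{equation}
\end{lemma}

\begin{proof}
Let $Y_0,Y_1,Y_2$ be independent copies of $Y$. Apply \eqref{f:ruzsa} with $r=1$ and with $(X_0,X_1,W_1)$ equal, respectively, to
$$(Y_0,\,-\lambda\mu Y_1,\,\lambda Y_2),\qquad(Y_0-\lambda Y_1,\,-\mu Y_1,\,-Y_2),\qquad(Y_0,\,-\lambda Y_1,\,-\lambda Y').$$
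In the second case use also \eqref{f:KV} and $d_Y(-\mu)\le d_Y(\mu)+\kappa(Y)$.
\end{proof}

Let $\mathbf Y$ be a labelled random vector in $F^n$, and let $L_1,\dots,L_n$ be a basis of linear forms on $F^n$. The corresponding \emph{pieces} are the sources
$$Y^{[i]}=(L_i\mathbf Y\mid L_1\mathbf Y,\dots,L_{i-1}\mathbf Y),\qquad1\le i\le n,$$
where the label of $\mathbf Y$ is retained. If $\mathbf Y$ consists of $n$ independent copies of a source $Y$, we call them \emph{pieces of $Y$ of order $n$}. For example, $a\cdot Y$ is a piece of $Y$.

A piece of a piece is again a piece, and the orders multiply. To see this, let $L'_1,\dots,L'_{n'}$ be the basis applied to $Y^{[i]}$. On an $n'\times n$ array of copies of $Y$, list first the forms $L_1,\dots,L_{i-1}$ of every row, then $L'_1\otimes L_i,\dots,L'_{n'}\otimes L_i$, and complete the list to a basis.

The next lemma is the fibring inequality of \cite{GGMT}.

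\begin{lemma}\label{l:fib}
One has $\sum_iH(Y^{[i]})=H(\mathbf Y)$. If $\mathbf Z=\sum_ra_r\mathbf Y_r$, where the $\mathbf Y_r$ are independent copies of $\mathbf Y$, then
\begin{equation}\label{f:fib}
H(\mathbf Z)-\sum_iH(a\cdot Y^{[i]})=\sum_iI\big(L_i\mathbf Z\,;\,(L_j\mathbf Y_r)_{j<i,\,r}\ \big|\ (L_j\mathbf Z)_{j<i}\big)\ge0.
\end{equation}
For pieces of a source $Y$, here $H(\mathbf Y)=nH(Y)$ and $H(\mathbf Z)=nH(a\cdot Y)$.
\end{lemma}

\begin{proof}
Use the chain rule and $H(a\cdot Y^{[i]})=H(L_i\mathbf Z\mid(L_j\mathbf Y_r)_{j<i,\,r})$.
\end{proof}

We shall use the entropic Balog--Szemer\'edi--Gowers lemma, \cite{Ta}, \cite{GGMT}, in the following form.

\begin{lemma}\label{l:BSG}
Let $X,X'$ be random elements of $F$, possibly dependent, with sum $S$. Let $X_1,X_2$ be conditionally independent copies of $X$ given $S$. Then
$$H(X_1+X_2\mid S)-H(X\mid S)\le3I(X;X')+2H(S)-H(X)-H(X').$$
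\end{lemma}

\begin{proof}
Put $X_i'=S-X_i$ and $E=X_1-X_2'=X_2-X_1'$. By submodularity,
$$H(E)+H(E,X_1,X_1')\le H(E,X_1)+H(E,X_1')\le2H(X)+2H(X').$$
As $H(E,X_1,X_1')=2H(X,X')-H(S)$, we get $H(E)\le2I(X;X')+H(S)$. It remains to note that $H(X_1+X_2\mid S)\le H(E)$ and $H(X\mid S)=H(X,X')-H(S)$.
\end{proof}

The last lemma of this section says that few multipliers can cause a large loss of entropy.

\begin{lemma}\label{l:count}
Let $(Y\mid U)$ and $(Z\mid V)$ be sources of entropy at most $H_0$, where $H_0\ge50$. Let $\xi\in F^*$ be random, with $(Z,V)$ independent of $(Y,U,\xi)$. If
$$H(Y\mid Z+\xi Y,\,U,V,\xi)\ge H_0/4,$$
then there are sets $\Xi(u,v)\subseteq F$ of size at most $e^{80H_0}$ with $\Pro(\xi\in\Xi(U,V))\ge\frac1{200}$.
\end{lemma}

\begin{proof}
Let $S_u$ be the set of $y$ with $\Pro(Y=y\mid U=u)\ge e^{-20H_0}$, and define $S'_v$ likewise for $Z$. These sets have size at most $e^{20H_0}$. By the Markov inequality, each of the events $Y\notin S_U$ and $Z\notin S'_V$ has probability at most $\frac1{20}$. Let $\Xi(u,v)$ consist of the quotients $(z'-z)/(y-y')$ with $z,z'\in S'_v$ and distinct $y,y'\in S_u$. Put $\pi=\Pro(\xi\in\Xi(U,V))$.

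Consider three further random variables, each equal to a dummy symbol unless stated otherwise:
\begin{itemize}
\item the first equals $Z$ if $Y\notin S_U$;
\item the second equals $Y$ if $Z\notin S'_V$;
\item the third equals $Y$ if $Y\in S_U$ and $\xi\in\Xi(U,V)$.
\end{itemize}
Together with $Z+\xi Y,U,V,\xi$, they determine $Y$. By independence, each of the first two has entropy at most $\log2+H_0/20$ given $U,V,\xi$. The third has entropy at most $\log2+20\pi H_0$. Hence $H_0/4\le3\log2+H_0/10+20\pi H_0$, and the lemma follows.
\end{proof}

\section{Reducing the doubling}

In this section we prove two propositions. The first passes from a slight loss of entropy to small doubling.

\begin{proposition}\label{p:moderate}
For all $\eps,\eta\in(0,1)$ there is $M$ such that the following holds in every field. If $0<H(Y+Y)\le(2-\eps)H(Y)$, then $Y$ has a piece $P$ of order at most $M$ with
$$H(P)\ge H(Y)/M,\qquad\kappa(P)\le\eta H(P).$$
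\end{proposition}

The second reduces a doubling which is already small. It requires arithmetic input. Call a non-empty tuple $\gamma_1,\dots,\gamma_s\in F^*$ an \emph{$\ell$-relation} if the powers $\gamma_i^{\ell!}$ are distinct and $\sum e_i\gamma_i=0$ for some non-zero integers $e_i$ with $\sum|e_i|\le\ell$. In characteristic $p$ with $0<p\le\ell$, the single element $1$ is an $\ell$-relation. The pair $1,2$ is a $3$-relation unless the characteristic is $2$, $3$ or $7$.

\begin{proposition}\label{p:decrement}
For every $\ell$ there is an integer $M=M(\ell)$ such that the following holds in every field. Let $(\gamma_i)$ be an $\ell$-relation, $Y$ a source and $0<R\le H(Y)/M$. Suppose that $\kappa(Y)\le R$ and that $d_Y(\gamma_i^j)\le R$ for all $i$ and $1\le j\le M$. Then $Y$ has a piece $P$ of order at most $M$ with
$$|H(P)-H(Y)|\le MR,\qquad\kappa(P)\le R/40.$$
\end{proposition}

\subsection{Stable sequences}

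Both propositions are proved by contradiction. Suppose that one of them fails, and take a counterexample $Y_\nu$, over a field $F_\nu$, for each $M=\nu$.
\begin{itemize}
\item In \emph{Case I}, that of Proposition \ref{p:moderate}, put $\rho_\nu=1$.
\item In \emph{Case II}, that of Proposition \ref{p:decrement}, put $\rho_\nu=R_\nu/H(Y_\nu)$, so that $\rho_\nu\to0$.
\end{itemize}
All limits are taken along a fixed non-principal ultrafilter, and we omit the index $\nu$. In Case II we may assume that $s$ and the $e_i$ do not depend on $\nu$.

Let $\KK$ be the prime subfield of the ultraproduct of the $F_\nu$ in Case I, and the subfield generated by the $\gamma_i$ in Case II. It is countable. A basis of linear forms over $\KK$ gives a basis over $F_\nu$ for almost all $\nu$, so we may speak of pieces of $Y$ over $\KK$. Each has a fixed finite order.

Let $\mathcal P$ be the set of such pieces $P$ with $\lim H(P)/H(Y)>0$. For $P\in\mathcal P$ and a non-zero vector $a$ over $\KK$, put
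$$f_P(a)=\lim\frac{H(a\cdot P)-H(P)}{\rho H(P)}\ge0.$$
The numbers $f_Y(a)$ are finite. In Case I this is clear. In Case II, Lemma \ref{l:dist} shows that $d_Y(\lambda)=O(R)$ for each $\lambda\in\KK^*$, and \eqref{f:KV} gives $H(a\cdot Y)\le H(Y)+\sum_{a_i\ne0}d_Y(-a_i)$. Since the entropies of the pieces from one basis have average $H(Y)$, it also follows that
\begin{equation}\label{f:near}
H(P)=H(Y)+O(R)\quad\text{for each $P\in\mathcal P$, in Case II.}
\end{equation}

Choose positive numbers $w_a$ such that
$$\Phi(P)=\sum_aw_a\sqrt{f_P(a)}$$
is finite for $P=Y$. In Case I we have $f_Y(1,1)\le1-\eps$, so we can arrange that $w_{(1,1)}=1$ and $\Phi(Y)<1$. In Case II we have $f_Y(1,\gamma_i^j)\le2$ for all $j\ge1$, so we can arrange that $w_a\ge(j+1)^{-2}$ for $a=(1,\gamma_i^{2^j})$, $j\ge0$.

If $P^{[1]},\dots,P^{[n]}$ are the pieces of $P\in\mathcal P$ from some basis, call $t_i=\lim H(P^{[i]})/(nH(P))$ the \emph{weight} of $P^{[i]}$. Below, terms with $t_i=0$ are omitted. By Lemma \ref{l:fib},
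\begin{equation}\label{f:super}
\sum_it_i=1,\qquad\sum_it_if_{P^{[i]}}(a)\le f_P(a).
\end{equation}

Call a sequence $(P_\mu)$ in $\mathcal P$ \emph{stable with profile $f$} if, as $\mu\to\infty$,
$$f_{P_\mu}(a)\to f(a)<\infty\qquad\text{and}\qquad t_{i,\mu}\,\big|f_{P_\mu^{[i]}}(a)-f(a)\big|\to0$$
for every $a$, every basis over $\KK$ and every $i$.

\begin{lemma}\label{l:stable}
There is a stable sequence whose profile satisfies $w_a\sqrt{f(a)}\le\Phi(Y)$ for all $a$.
\end{lemma}

\begin{proof}
Take $P_\mu$ with $\Phi(P_\mu)\le\Phi(Y)$ and $\Phi(P_\mu)\to\inf_{\mathcal P}\Phi$, and let $f=\lim f_{P_\mu}$. Fix a basis, and write $f_0$ and $f_i$ for $f_{P_\mu}$ and $f_{P_\mu^{[i]}}$. By \eqref{f:super} and concavity, each
$$\sigma_a=\sqrt{f_0(a)}-\sum_it_i\sqrt{f_i(a)}$$
is non-negative. Also $\sum_aw_a\sigma_a\le\Phi(P_\mu)-\inf\Phi\to0$. Using \eqref{f:super} again,
$$\sum_it_i\big(\sqrt{f_i(a)}-\sqrt{f_0(a)}\big)^2\le2\sigma_a\sqrt{f_0(a)}\to0.$$
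As $t_if_i(a)$ is bounded, the Cauchy--Schwarz inequality completes the proof.
\end{proof}

Fix this profile $f$. From now on we omit the index $\mu$ as well, and take limits first in $\nu$ and then in $\mu$. Given a stable $P$, we write $x\lesssim y$ if $\lim(x-y)/(\rho H(P))\le0$, and $x\approx y$ if also $y\lesssim x$. Stability has three consequences.

\smallskip
(S1) A piece of $P$ whose weight has a positive limit is stable with the same profile. This is because its pieces are pieces of $P$, and weights multiply. Passing to such a piece does not change the meaning of $\lesssim$.

\smallskip
(S2) For pieces of $P$, the left-hand side of \eqref{f:fib} is $\approx0$. Hence so is each mutual information on the right.

\smallskip
(S3) Put $h=\log(1+f)$ in Case I and $h=f$ in Case II. Then
\begin{equation}\label{f:segre}
h(a\otimes b)=h(a)+h(b).
\end{equation}
Indeed, $(a\otimes b)\cdot P=a\cdot(b\cdot P)$, and (S1) applies to $b\cdot P$.

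\smallskip
The function $h$ is non-negative. It is unchanged by permuting the entries of a vector or by scaling the vector, and it does not increase when entries are deleted. In particular $h(S)$ makes sense for a finite set $S\subset\KK$ with a non-zero element.

\subsection{Integer vectors}

\begin{lemma}\label{l:frob}
In both cases $h(a)\le h(\one_n)$ for every non-zero $a\in\KK^n$ whose entries lie in the image of $\Z$.
\end{lemma}

\begin{proof}
Let $S_m$ be the set of entries of $a^{\otimes m}$, so that $|S_m|\le(m+1)^n$. The vector $a^{\otimes m}$ is obtained from $S_m\otimes\one_{n^m}$ by deleting entries. By \eqref{f:segre},
$$m\,h(a)\le h(S_m)+m\,h(\one_n),$$
and it suffices to show that $h(S_m)=o(m)$. In Case I, $h(S_m)\le\log|S_m|$. If $\KK$ has positive characteristic, then $h(S_m)$ is bounded. So assume that we are in Case II and that $\KK$ has characteristic zero.

For vectors $b,b'$ of equal length with $b+b'\ne0$, we have
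\begin{equation}\label{f:triangle}
h(b+b')\le h(b,b')+h(1,1)+h(1,-1),
\end{equation}
where $(b,b')$ is the concatenation. To prove this, apply \eqref{f:ruzsa} with $r=1$, where $X_0$ and $X_1$ are the forms $b$ and $b'$ in the same copies of $P$, and $W_1=(b,b')\cdot P$. The two coefficient vectors on the right are subvectors of $(b,b')\otimes(1,-1)$ and $(b,b')\otimes(1,1)$, so \eqref{f:segre} gives \eqref{f:triangle}.

Suppose that $|S|\le2^j$ and that every element of $S$ is a sum of at most $2^j$ elements of $S'\cup(-S')$. Then $S$, as a vector, is a sum of $2^j$ vectors with entries in $S'\cup(-S')\cup\{0\}$. Each application of \eqref{f:triangle} halves the number of summands and doubles their length. After $j$ applications we reach a subvector of $S'\otimes(1,-1,0)\otimes\one_{4^j}$. Hence
\begin{equation}\label{f:sums}
h(S)\le h(S')+O(j+1).
\end{equation}

Let $\dd_m=(1,2,4,\dots,2^{m-1})$. As $h(\dd_{m+m'-1})\le h(\dd_m)+h(\dd_{m'})$, the limit $\alpha=\lim h(\dd_m)/m$ exists. By Lemma \ref{l:stable}, $h(1,\gamma_i^{2^j})=O((j+1)^4)$. Taking tensor products, we see that the set of all monomials in the $\gamma_i$ of degree $O(m)$ has $h=O(\log^5m)$.

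The \emph{length} of an integer polynomial is the sum of the absolute values of its coefficients. Writing the coefficients in binary and using \eqref{f:sums}, we obtain the following.

\smallskip
$(*)$ \emph{Fix $\Lambda\ge1$. If $S$ consists of $m^{O(1)}$ values at $(\gamma_i)$ of integer polynomials of degree $O(m)$ and length at most $\Lambda^m$, then $h(S)\le\alpha m\log_2\Lambda+o(m)$.}

\smallskip
It therefore remains to prove that $\alpha=0$. Put $\xi_j=\sum_ie_i\gamma_i^j$, so that $\xi_1=0$. Since the $\gamma_i^{\ell!}$ are distinct, the Vandermonde determinant shows that $\xi_j\ne0$ for some $j\equiv1\pmod{\ell!}$. All prime factors of this $j$ exceed $\ell$. Removing them one at a time, we find $j_0$ and a prime $q>\ell$ such that $\xi_{j_0}=0$ and $\xi:=\xi_{qj_0}\ne0$. Now
$$\xi=\xi_{qj_0}-\xi_{j_0}^q=q\zeta,$$
where $\zeta$ is the value of an integer polynomial. Let $\Lambda$ be the length of that polynomial.

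For $0\le i\le m$, the element
$$\zeta^m(q\Lambda)^i=(\Lambda\xi)^i\zeta^{m-i}$$
is the value of a polynomial of length at most $(\ell\Lambda)^m$. By $(*)$ and scale invariance,
$$h\big(1,q\Lambda,\dots,(q\Lambda)^m\big)\le\alpha m\log_2(\ell\Lambda)+o(m).$$
On the other hand, every power of two up to $(q\Lambda)^m$ is a sum of $O(m)$ entries of this vector. By \eqref{f:sums}, the left-hand side is at least $\alpha m\log_2(q\Lambda)-o(m)$. As $q>\ell$, we get $\alpha=0$.
\end{proof}

\subsection{Vanishing of the doubling}

\begin{lemma}\label{l:end}
In both cases $f(1,1)=0$.
\end{lemma}

\begin{proof}
Put $\beta=f(1,1)$ and $c=\lim(1-\rho\beta)$. Then $c>0$, because $\beta\le\Phi(Y)^2<1$ in Case I. For a source $Q$, let $\kappa^\circ(Q)=H(Q_1+Q_2)-H(Q)$, where now $Q_1,Q_2$ have the \emph{same} label and are conditionally independent copies of $Q$ given that label.

\smallskip
\emph{Step 1. For every large integer $r$ there is a stable $Q$ with profile $f$ such that}
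\begin{equation}\label{f:inner}
\kappa^\circ(Q)\lesssim\frac{8\beta}{cr}\,\rho H(Q).
\end{equation}
Let $n=2^r$, and take independent copies $P_\omega$, $\omega\in\{0,1\}^n$, of our stable $P$. For non-empty $J\subseteq\{1,\dots,n\}$ put
$$S=\sum_\omega P_\omega,\qquad T_J=\sum_\omega\Big(\sum_{i\in J}\omega_i\Big)P_\omega,\qquad\varphi(|J|)=H(T_J\mid S).$$
If $J,J'$ are disjoint, then
\begin{equation}\label{f:indep}
I(T_J;T_{J'}\mid S)\approx0.
\end{equation}
Indeed, arrange the $P_\omega$ in an array whose rows are indexed by $(\omega_i)_{i\in J}$. Then $T_J$ is a function of the row sums, while $S$ and $T_{J'}$ are two independent linear forms $L_1,L_2$ in the column sums. So \eqref{f:indep} follows from (S2), applied to the term $i=2$ of \eqref{f:fib} with all $a_r=1$.

Let $Z=\one_{2^{n-1}}\cdot P$. By (S1) and Lemma \ref{l:frob},
$$\varphi(1)=2H(Z)-H(Z+Z)\approx(1-\rho\beta)H(Z),\qquad\varphi(n)\lesssim H(Z+Z)\approx(1+\rho\beta)H(Z).$$
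By \eqref{f:indep}, $\varphi(2j)\gtrsim\varphi(j)$. Hence for some power of two $j<n$,
$$\varphi(2j)-\varphi(j)\lesssim2\rho\beta H(Z)/r,\qquad\varphi(j)\gtrsim(1-\rho\beta)H(Z).$$
Take disjoint $J,J'$ of size $j$, and let $Q=(T_J\mid S,\,T_J+T_{J'})$. The three forms are linearly independent in every characteristic, so $Q$ is a piece of $P$. By \eqref{f:indep}, $H(Q)\approx2\varphi(j)-\varphi(2j)$. For large $r$ this gives $\lim H(Q)/H(Z)\ge c/2$, so $Q$ is stable. Lemma \ref{l:BSG}, applied conditionally on $S$ and the labels, yields
$$\kappa^\circ(Q)\le3I(T_J;T_{J'}\mid S)+2\varphi(2j)-2\varphi(j)\lesssim4\rho\beta H(Z)/r.$$
This proves \eqref{f:inner}.

\smallskip
\emph{Step 2.} Write $\theta(X;X')=H(X+X')-H(X')$. By \eqref{f:KV}, $\theta$ satisfies the triangle inequality. Let $Q_1,\dots,Q_4$ be independent copies of $Q$, with independent labels, and let $S$ now denote their sum. Put
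$$X=(Q_1\mid Q_1+Q_4),\qquad W=Q_2-Q_3,\qquad\iota=I(Q_1+Q_2;\,Q_1+Q_3\mid S).$$
We claim that
\begin{equation}\label{f:period}
\theta(X;W)\le12\kappa^\circ(Q)+\iota.
\end{equation}

Fix the values of the four labels. Let $\mathbf Q=(Q_1,\dots,Q_4)$, let $\mathbf Q'$ be an independent copy with the same labels, and put $\Delta=H(\mathbf Q+\mathbf Q')-H(\mathbf Q)$. By Lemma \ref{l:fib}, every piece of the vector $\mathbf Q$ has $\kappa\le\Delta$. Two such pieces are $W$ and $V=(Q_1+Q_2\mid S)$. Observe that $X=(Q_1+Q_2\mid S,Q_2,Q_3)$ refines $V$, and that
$$V'=(Q_1+Q_2\mid S,\,Q_1+Q_3)=(Q_2-Q_3\mid S,\,Q_1+Q_3)$$
refines both $V$ and $W$. Therefore
$$\theta(X;V)\le\Delta,\qquad\theta(V;V')\le\Delta+H(V)-H(V'),\qquad\theta(V';W)\le\Delta.$$
Add these inequalities and average over the labels. The mean of $\Delta$ is $4\kappa^\circ(Q)$, and the mean of $H(V)-H(V')$ is $\iota$. Since $X$ and $W$ depend on disjoint sets of labels, \eqref{f:period} follows.

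\smallskip
\emph{Step 3.} As in \eqref{f:indep}, $\iota\approx0$. The source $X$ is a piece of $Q$ with $H(X)\approx(1-\rho\beta)H(Q)$, so it is stable. By \eqref{f:KV}, for every $m$,
$$H_X(m)-H(X)\le H(W)-H(X)+m\,\theta(X;W).$$
Divide by $\rho H(Q)$ and pass to the limit, using \eqref{f:inner} and \eqref{f:period}. We get
$$c\,f(\one_m)\le f(1,-1)+\beta+\frac{96\beta m}{cr}.$$
Letting $r\to\infty$, we see that $f(\one_m)$ is bounded in $m$. But $f(\one_{2^j})\ge h(\one_{2^j})=j\,h(1,1)$. Hence $\beta=0$.
\end{proof}

\begin{proof}[Proof of Propositions \ref{p:moderate} and \ref{p:decrement}]
By Lemma \ref{l:end}, there is $P\in\mathcal P$ with $f_P(1,1)$ as small as we please. Its order is fixed, $\lim H(P)/H(Y)>0$, and in Case II it satisfies \eqref{f:near}. So for almost all $\nu$ the source $Y_\nu$ is not a counterexample.
\end{proof}

We shall use Proposition \ref{p:decrement} in an iterated form.

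\begin{corollary}\label{c:descent}
Let $M=M(\ell)$ and $t\ge1$. Let $W$ be a source with $H(W)>0$ and $\kappa(W)\le u$, where $u=H(W)/(80M)$. Suppose that for every piece $Q$ of $W$ of order at most $M^t$ there is an $\ell$-relation $(\gamma_i)$ with
$$d_Q(\gamma_i^j)\le16\kappa(Q)+2^{-t}u\qquad\text{for all $i$ and $1\le j\le M$.}$$
Then some such piece has $\kappa(Q)\le2^{-t}u$ and $|H(Q)-H(W)|\le H(W)/2$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{p:decrement} successively with $R=20\cdot2^{-i}u$, for $i=0,\dots,t-1$. The entropy moves by at most $40Mu=H(W)/2$ in total. So the current piece $Q$ always satisfies $R\le H(Q)/M$.
\end{proof}

\section{Estimates for longer sums}

The aim of this section is to find a piece whose entropy at most doubles under a very long sum. What matters is that the number of summands is large compared with the factor by which the entropy of the piece exceeds that of the original source. Proposition \ref{p:moderate} gives no such comparison.

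\begin{lemma}\label{l:growth}
For every integer $E\ge1$ there is $\rho(E)\in(0,\frac12)$ with the following property. If $0<\rho\le\rho(E)$ and $\kappa(Y)\le\rho H(Y)$, then $Y$ has a piece $P$, of order bounded in terms of $\rho$ and $E$, such that $|H(P)-H(Y)|\le H(Y)/2$ and
$$H_P(j)\le2H(P)\qquad\text{for all }j\le\rho^{-E}.$$
\end{lemma}

\begin{proof}
Let $q=9^E$ and $u_P(j)=H_P(j)-H(P)$. We claim that if $j\ge q$ and $u_P(j)\le R$, then $P$ has a piece $P'$ of order at most $q^{q^2}$ with
$$|H(P')-H(P)|\le qR,\qquad u_{P'}(qj)\le3R.$$

Use the basis on $F^q$ which consists of the sum of the coordinates, followed by $q-1$ of the coordinates. The first piece has entropy $H(P)+u_P(q)$ and the others have entropy at most $H(P)$. By Lemma \ref{l:fib}, all these entropies are within $u_P(q)\le u_P(j)$ of $H(P)$, and
$$\sum_iu_{P^{[i]}}(j)\le q\,u_P(j).$$
If some piece has $u_{P^{[i]}}(j)<(1-1/q)u_P(j)$, replace $P$ by it and repeat, at most $q^2$ times. The entropy moves by at most $qR$ in total.

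If $q^2$ replacements are made, then $u_P(j)\le R/q$, and $u_P(qj)\le2q\,u_P(j)\le2R$ by concavity. Otherwise the last display gives $u_{P^{[1]}}(j)\le2u_P(j)$, whence $u_P(qj)=u_P(q)+u_{P^{[1]}}(j)\le3R$. This proves the claim.

Now start from $u_Y(q)\le q\rho H(Y)$. Let $r$ be the least integer with $q^r\ge\rho^{-E}$, so that $3^{r-1}\le\rho^{-1/2}$. After $r-1$ applications of the claim, both $u_P(q^r)$ and $|H(P)-H(Y)|$ are at most $q^2\rho^{1/2}H(Y)$. It suffices to take $\rho(E)=(2q^2)^{-2}$.
\end{proof}

\begin{proposition}\label{p:long}
There is an absolute constant $\rho_1>0$ such that for every $\Lambda\ge1$ there are integers $r,n$ with the following property. Suppose that the characteristic is not $2$, $3$ or $7$, that $H(Y)>0$, and that $\kappa(Y)\le\rho_1H(Y)$. Then $Y$ has a piece $P$ of order at most $n$ with
$$H(Y)/n\le H(P)\le rH(Y)/\Lambda,\qquad H_P(400r^2)\le2H(P).$$
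\end{proposition}

\begin{proof}
We first show that there are absolute constants $E,\rho_1$ with the following property. If $0<\rho\le\rho_1$ and $\kappa(Y)\le\rho H(Y)$, then $Y$ has a piece $Q$, of order bounded in terms of $\rho$, with
\begin{equation}\label{f:square}
\kappa(Q)\le\rho^2H(Q),\qquad H(Y)/4\le H(Q)\le\rho^{-E}H(Y).
\end{equation}

Let $M=M(3)$, and put
$$t=\lceil2\log_2(1/\rho)\rceil,\qquad m=80\cdot2^tM^{t+2},\qquad s=\lceil160M\log(2m)\rceil.$$
There is an absolute integer $E$ such that $8m$ and $2^s$ are at most $\rho^{-E}$ for all $\rho\le\frac12$. Let $\rho_1=\rho(E)$, and take $P$ from Lemma \ref{l:growth}.

Recall that $\dd_m=(1,2,\dots,2^{m-1})$. For $0\le i\le s$, the entropy of $\dd_m\cdot(\one_{2^i}\cdot P)$ lies between $H(P)$ and $2mH(P)$. By the pigeonhole principle there is $Z=\one_{2^i}\cdot P$ such that $W=\dd_m\cdot Z$ satisfies
$$\kappa(W)\le\big((2m)^{1/s}-1\big)H(W)\le\frac{H(W)}{80M}=:u.$$

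Let $W'=\dd_{m-M}\cdot Z$. By \eqref{f:KV}, $H(\dd_j\cdot Z)$ is concave in $j$, with value $0$ at $j=0$. Hence $H(W)-H(W')\le MH(W)/m$. For $0\le j\le M$, the source $2^jW'$ is the refinement of $W$ obtained by revealing $M$ of its $m$ summands.

Let $Q$ be a piece of $W$ of order at most $M^t$, and let $Q'$ be the piece of $W'$ given by the same forms. Then $2^jQ'$ refines $Q$ for $0\le j\le M$. In particular $H(Q')\le H(Q)$, and the same is true for the other pieces from that basis. Lemma \ref{l:fib} now gives
$$H(Q)-H(Q')\le M^t\big(H(W)-H(W')\big)\le2^{-t}u.$$
By \eqref{f:common}, $d_Q(2^j)\le2\kappa(Q)+2^{-t}u$ for $0\le j\le M$. So Corollary \ref{c:descent} applies with the $3$-relation $1,2$, and it yields \eqref{f:square}.

Iterate \eqref{f:square} $i$ times, starting from $\rho_1$, and put $\rho=\rho_1^{2^i}$. We obtain a piece $Q$ with $\kappa(Q)\le\rho H(Q)$ and $4^{-i}H(Y)\le H(Q)\le\rho^{-E}H(Y)$. Let $r=\lceil\rho^{-2E}\rceil$, and choose $i$ so large that
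$$2\rho^{-E}\le r/\Lambda,\qquad400r^2\le\rho^{-5E},\qquad\rho\le\rho(5E).$$
One more application of Lemma \ref{l:growth}, with $5E$ in place of $E$, completes the proof.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

Put $K=N^\delta$. Every parameter chosen below depends only on $k$ and $\eps$, and $\delta$ is chosen last. Since $N\ge1/\delta$, we may take $N$ as large as we need. By the Pl\"unnecke--Ruzsa inequalities, \cite{TV}, $|C^{(j)}|\le K^jN$ and $|C/C|\le K^2N$.

Let $X$ be the source $x_1$ if \eqref{f:def1} holds, and the source $(x_1b_1\mid x_1)$ otherwise. Then
$$H_X(k)\le kH(X)-\eps\log N,\qquad\frac\eps k\log N\le H(X)\le\frac1\eps\log N.$$
The first inequality persists when $k$ is increased, so we may assume that $k$ is a power of two. Then $H_X(2j)\le(2-\eps')H_X(j)$ for some $j<k$, where $\eps'=\eps'(k,\eps)>0$. Proposition \ref{p:moderate} gives the following.

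\smallskip
$(**)$ \emph{For every $\eta>0$ there is $L=L(\eta)$ such that $X$ has a piece $Y$ of order at most $L$ with $\kappa(Y)\le\eta H(Y)$ and $L^{-1}\log N\le H(Y)\le L\log N$.}

\subsection{Pieces are almost invariant}

Let $(Y\mid U)$ be a piece of $X$ of order $n$, and put $\tau=(n+2)\log K$. The pair $(Y,U)$ is the image of a uniform $\xx\in D^n$ under a random linear map independent of $\xx$. The randomness of the map comes from the $b_i$.

Let $c\in C$ be uniform and independent, and put $\zz=c\xx$. Given $\zz$, the element $c$ is uniform on
$$C_\zz=\{c'\in C:\ \zz/c'\in D^n\}.$$
As $\zz$ takes at most $K^n|D|^n$ values, for every $\sigma>0$ we have
\begin{equation}\label{f:fibre}
H(c\mid\zz)\ge\log N-n\log K,\qquad\Pro\big(|C_\zz|<\sigma NK^{-n}\big)\le\sigma.
\end{equation}

Given all of the above, choose $c_1,\dots,c_r$ independently and uniformly from $C_\zz$. Put $g_i=c/c_i$ and $\bg=(g_1,\dots,g_r)$. Each $g_i\xx=\zz/c_i$ is uniform on $D^n$. Hence
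\begin{equation}\label{f:law}
(g_iY,\,g_iU)\ \text{ has the same distribution as }\ (Y,U).
\end{equation}
Moreover, $H(\bg)\le r\log|C/C|$ and $H(\bg\mid\xx)\ge H(\bg\mid\xx,c)=rH(c\mid\zz)$. So $I(\bg;\xx)\le r\tau$, and consequently
\begin{equation}\label{f:cheap}
H(Y\mid U,\bg)\ge H(Y)-r\tau.
\end{equation}

\begin{lemma}\label{l:inv}
There is $T\subseteq C$ with $|T|\ge N/(16K^n)$ such that $d_Y(\lambda)\le8\kappa(Y)+4\tau$ for all $\lambda\in T/T$.
\end{lemma}

\begin{proof}
Take $r=1$. Apply \eqref{f:common} with $Y'$ equal to $Y$ conditioned on $g_1=\lambda$, and average over $\lambda$. By \eqref{f:law}, each of the first two terms on the right has mean at most $H(Y+Y)$. With \eqref{f:cheap}, this shows that the mean of $d_Y(g_1)$ is at most $2\kappa(Y)+\tau$. So
$$d_Y(c/c_1)\le4\kappa(Y)+2\tau$$
with probability at least $\frac12$. By \eqref{f:fibre}, we can fix $\zz$ and $c$ so that $|C_\zz|\ge N/(4K^n)$ and at least a quarter of the elements $c_1\in C_\zz$ satisfy this inequality. Let $T$ be the set of these elements, and use Lemma \ref{l:dist}.
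\end{proof}

\subsection{Short relations}

Let $\TT_r(S)$ be the number of solutions of $s_1+\dots+s_r=s_1'+\dots+s_r'$ in a set $S$.

\begin{lemma}\label{l:energy}
If the characteristic is not $2$, $3$ or $7$, then $\TT_r(C^{-1})\ge N^{3r/2}$ for some $r=r(k,\eps)$.
\end{lemma}

\begin{proof}
Apply $(**)$ with $\eta=\rho_1$, and then Proposition \ref{p:long} with $\Lambda=1000L(\rho_1)$. We obtain $r$ and a piece $(Y\mid U)$ of $X$, of bounded order $n$, such that
$$\log N\ll_{k,\eps}H(Y)\le\frac{r}{1000}\log N,\qquad H_Y(400r^2)\le2H(Y).$$
By concavity, $H_Y(j+j')-H_Y(j)\le2j'H(Y)/j$ for $1\le j\le400r^2$ and all $j'\ge0$.

Take $\bg$ as above. Let $\xi=g_1+\dots+g_r$ if this sum is non-zero, and omit the last term otherwise, so that $\xi\ne0$. Take independent sources
$$(Z\mid V)=-\one_{400r^2}\cdot Y,\qquad W_1,\dots,W_r=\one_{20r}\cdot Y,$$
built from fresh copies of $Y$. Apply \eqref{f:ruzsa} conditionally on $\bg$ and all labels, with $X_0=Z$ and $X_i=g_iY$. Here $X_1,\dots,X_r$ use the same sample of $Y$, and $X_r$ is replaced by $0$ if its term was omitted. By \eqref{f:law}, $H(X_i+W_i\mid\bg)\le H_Y(20r+1)$. Hence
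\begin{align*}
H(Z+\xi Y\mid U,V,\bg)&\le H_Y(420r^2)+r\big(H_Y(20r+1)-H_Y(20r)\big)\\
&\le H(Z)+H(Y)/5.
\end{align*}
Together with \eqref{f:cheap}, for small $\delta$ this gives
$$H(Y\mid Z+\xi Y,\,U,V,\bg)\ge\tfrac45H(Y)-r\tau\ge\tfrac12H(Y).$$

So Lemma \ref{l:count} applies with $H_0=2H(Y)$. With probability at least $\frac1{200}$, the sum $g_1+\dots+g_r$ lies in $\Xi(U,V)\cup\{0\}$, a set of size at most $2N^{r/6}$. By \eqref{f:fibre}, we can fix $\zz,c,U,V$ so that $|C_\zz|\ge N/(400K^n)$ and the conditional probability of this event is at least $\frac1{400}$. The $g_i$ are then independent and uniform on $cC_\zz^{-1}$. By the Cauchy--Schwarz inequality,
$$\TT_r(C^{-1})\ge\frac{|C_\zz|^{2r}}{400^2\cdot2N^{r/6}}\ge N^{3r/2}.\qedhere$$
\end{proof}

Put $\ell=\max(2r,7)$ and $M=M(\ell)$.

\begin{lemma}\label{l:rel}
Let $Q$ be a piece of $X$ of order $n$. If $\delta$ is small enough in terms of $n,k,\eps$, then there is an $\ell$-relation $(\gamma_i)$ with
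$$d_Q(\gamma_i^j)\le16\kappa(Q)+8(n+2)\log K\qquad\text{for all $i$ and $1\le j\le M$.}$$
\end{lemma}

\begin{proof}
In characteristic $2$, $3$ or $7$, take the single element $1$, for which $d_Q(1)\le2\kappa(Q)$.

Otherwise let $T$ be given by Lemma \ref{l:inv} for $Q$. By the Ruzsa covering lemma, \cite[Lemma 2.14]{TV}, $C^{(j)}$ is covered by at most $|C^{(j)}T|/|T|\le16K^{n+j+1}$ dilates of $T/T$. Classify the elements $c\in C$ according to which dilate contains $c^j$, for each $j\le M$. Then split every class into at most $\ell!$ parts on which $c\mapsto c^{\ell!}$ is injective. This partitions $C$ into $s\le\ell!\,(16K^{n+M+1})^M$ parts. If $c,c'$ lie in the same part, then $(c/c')^j$ is a product of two elements of $T/T$ for every $j\le M$.

The quantity $\TT_r(S)^{1/2r}$ is the $L^{2r}$ norm of the Fourier transform of $S$. By the triangle inequality and Lemma \ref{l:energy}, some part $C'$ has
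$$\TT_r(C'^{-1})\ge s^{-2r}N^{3r/2}>r!\,N^r.$$
So two different multisets of $r$ elements of $C'^{-1}$ have the same sum. After cancellation we get $\sum e_i/c_i=0$, with distinct $c_i\in C'$ and non-zero integers $e_i$ such that $\sum|e_i|\le2r$. Take $\gamma_i=c_1/c_i$.
\end{proof}

\subsection{The subfield}

Apply $(**)$ with $\eta=1/(80M)$. Call the resulting piece $W$, and let $L=L(\eta)$. Choose $i_0$ with $2^{i_0-1}\ge200L$, and put $t=10i_0+1$.

For small $\delta$, Lemma \ref{l:rel} verifies the hypothesis of Corollary \ref{c:descent}. We get a piece $Q$ of $X$, of order $n\le LM^t$, with
$$\frac{\log N}{2L}\le H(Q)\le2L\log N,\qquad\kappa(Q)\le2^{-t}H(Q)/40.$$
Put $R=2^{-t}H(Q)$ and
$$\Ka(s)=\{0\}\cup\{\lambda\in F^*:\ d_Q(\lambda)\le s\}.$$
We need three properties of these sets.

First, for small $\delta$, Lemma \ref{l:inv} gives $T\subseteq C$ with $|T|>N^{1-\eps}\ge N^{1/2}$ and $T/T\subseteq\Ka(R)$. If $C$ is a group and $DC=D$, we may take $T=C$. Indeed, $g\xx$ is then uniform on $D^n$ for every $g\in C$, so that $d_Q(g)=d_Q(1)\le2\kappa(Q)$.

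Second, for $s\ge R$, Lemma \ref{l:dist} shows that sums, differences, products and quotients of two elements of $\Ka(s)$ lie in $\Ka(4s)$.

Third, apply Lemma \ref{l:count} to two copies of $Q$, with $-\xi$ independent of them and uniform on any finite set of non-zero elements of $\Ka(H(Q)/2)$. This gives
\begin{equation}\label{f:size}
|\Ka(H(Q)/2)|\le1+200e^{80H(Q)}<N^{200L}.
\end{equation}

Let $S_i=\Ka(2^{10i}R)$ for $0\le i\le i_0$, so that $S_{i_0}=\Ka(H(Q)/2)$. For $i<i_0$ put
$$G_i=\Big\{\frac{a-b}{a'-b'}:\ a,b,a',b'\in S_i,\ a'\ne b'\Big\}.$$
Then $S_i\subseteq G_i\subseteq\Ka(16\cdot2^{10i}R)$. Suppose that $G_i$ is not closed under both addition and multiplication. Then there is $\xi\in\Ka(64\cdot2^{10i}R)\setminus G_i$. The set $S_i+\xi S_i$ has $|S_i|^2$ elements and lies in $S_{i+1}$.

If this happened for every $i<i_0$, we would have $|S_{i_0}|\ge N^{2^{i_0-1}}$, contrary to \eqref{f:size}. So some $G=G_i$ is a finite subfield. It contains $T/T$, and $|G|<N^{200L}\le N^{1/\delta}$. Thus $T$ lies in a dilate of $G$, and $C\subseteq G$ in the group case. Theorem \ref{t:main} is proved. \qed

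\section{Applications to multiplicative subgroups}\label{s:subgroups}

For a genuine subgroup, the only subfield that matters is the one it generates.

\begin{theorem}\label{t:subgroups}
For every $k\ge2$ and $0<\eps\le\frac12$ there is $\delta>0$ with the following property. Let $q$ be any prime power, and let $\G\subseteq\F_q^*$ be a subgroup which lies in no proper subfield, with $1/\delta\le|\G|<q^\delta$.

Every $\G$-invariant set $Q\subseteq\F_q^*$ with $|Q|\le|\G|^{1/\eps}$ satisfies $|kQ|\ge|Q|^k|\G|^{-\eps}$. In particular,
\begin{equation}\label{f:kG}
|k\G|\ge|\G|^{k-\eps}.
\end{equation}
Further, if $A,B\subseteq\F_q$ and $|A|,|B|\le|\G|^{1/\eps}$, then $|A+\gamma B|\ge|A||B|\,|\G|^{-\eps}$ for all but at most $\eps|\G|$ elements $\gamma\in\G$.
\end{theorem}

\begin{proof}
If the first claim fails, then \eqref{f:def1} holds with $C=\G$ and $D=Q$.

If the second claim fails, then for independent uniform $a\in A$, $b\in B$, $\gamma\in\G$ we have
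$$H(a+\gamma b\mid\gamma)-H(a)\le\log|B|-\eps^2\log|\G|.$$
As in the proof of Theorem \ref{t:ABC}, this gives \eqref{f:def2} with $C=D=\G$ and with $\lceil2/\eps^3\rceil$ summands.

In either case, Theorem \ref{t:main} places $\G$ in a subfield of size at most $|\G|^{1/\delta}<q$, a contradiction.
\end{proof}

Let us compare \eqref{f:kG}, for $k=2$, with the literature. In prime fields the exponent $\frac32$ is due to Heath-Brown and Konyagin, \cite{HBK}. Up to logarithms, it was raised to $\frac85$ by Hart, \cite{Ha}, and to $\frac53$, for subgroups of even order, by Vyugin and Shkredov, \cite{VS}. These bounds cover the range $|\G|\ll\sqrt p$, which is wider than ours. The survey table in \cite{CCS} lists a quadratic bound only for $|\G|<\log_3p$.

Over a general $\F_q$, Cochrane, Cochrane and Spencer, \cite{CCS}, recently obtained the exponent $\frac32$ for subgroups which generate the field and have $|\G|<q^{2/3}$. They also observed that for coprime $2\le a<b$ and $q=p^{ab}$, the group $\G=\F_{p^a}^*\F_{p^b}^*$ has size about $q^{(a+b-1)/(ab)}$, while $|\G+\G|$ is about $|\G|^{2-2/(a+b-1)}$. So in Theorem \ref{t:subgroups} the number $\delta$ must tend to zero with $\eps$.

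\end{document}
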